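\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\gJ}{\mathbf{J}}
\newcommand{\gK}{\mathbf{K}}
\newcommand{\gQ}{\mathbf{Q}}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\gS}{\mathbf{S}}
\newcommand{\gT}{\mathbf{T}}
\newcommand{\gY}{\mathbf{Y}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sY}{\mathsf{Y}}
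\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RBS}{\mathrm{RBS}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\res}{\mathrm{res}}

\title[Optimal stability slopes over Dedekind domains]{Optimal stability slopes for\\ general linear groups over Dedekind domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the automorphism groups of finitely-generated projective modules over an arbitrary Dedekind domain satisfy homological stability of slope $\tfrac23$ with integer coefficients, and of slope $1$ after inverting $2$. Both slopes are optimal. We also show that the reductive Borel--Serre spaces of any Dedekind domain satisfy integral homological stability of slope $1$.
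\end{abstract}

\maketitle

\section{Introduction}

Randal-Williams \cite{RW24} has proved that general linear groups over any Dedekind domain are homologically stable with slope $\tfrac12$, with respect to all stabilisation maps at once. The purpose of this note is to replace $\tfrac12$ by the best possible slopes, with no hypothesis on the ring. The main new point is that the affine groups which appear as stabilisers in the classical stability argument themselves form $E_\infty$-algebras. Because of this their contribution can be controlled using the single unit $-1$, where one usually asks for many units. What is left over is $2$-primary, and we bound it by a generic stability theorem of slope $\tfrac23$.

\subsection{Notation}

Throughout, $\cO$ is a Dedekind domain, $M$ is a finitely-generated projective $\cO$-module, and $L$ is a projective $\cO$-module of rank $1$. We state results in terms of the relative groups $H_d(\GL(M\oplus L),\GL(M))$, with integer coefficients unless others are shown. If these vanish for $d<c$, then the stabilisation map is an epimorphism for $d<c$ and an isomorphism for $d<c-1$.

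For an abelian group $(P,\star,\sigma)$ and a coefficient ring $k$, we follow \cite{RW24} in writing $A_P$ for the commutative $k$-algebra generated by the elements of $P$, in grading $1$, subject to $\rho\cdot\rho'=\sigma\cdot(\rho\star\rho')$. The element $\sigma$ is not a zero-divisor, and $A_P/\sigma$ is concentrated in gradings $0$ and $1$. By Steinitz's theorem $\bigoplus_{[M]}H_0(\GL(M);k)$, graded by rank, is $A_\cO:=A_{\Pic(\cO)}$.

\subsection{Earlier results}

Stability of slope $\tfrac14$ is due to Charney \cite{Charney}, and slope $\tfrac12$ to van der Kallen \cite{vdK} for free modules and to Friedrich \cite{Friedrich} in general. Theorems 1.1 and 1.2 of \cite{RW24} say that the relative groups vanish for $2d<\rk(M)$, and that the $A_\cO$-module $\bigoplus_{[M]}H_d(\GL(M))$ has generators in gradings $\leq 2d$ and relations in gradings $\leq 2d+1$. Wang \cite{Wang} records $\tfrac12$ as the best slope known for a general Dedekind domain, and proves that the slope cannot exceed $\tfrac23$ if $\cO$ has $\bF_2$ as a quotient.

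More is known for free modules over special rings. Slope $1$ holds for rings with many units \cite{NS,Schlichting}. With $\bZ[\tfrac12]$-coefficients it was proved by Kupers, Miller, and Patzt \cite{KMP} for $\bZ$ and the Gaussian and Eisenstein integers. Bernard, Miller, and Sroka \cite{BMS} extended this to a class of rings whose complexes of partial bases are Cohen--Macaulay, which includes Euclidean domains and rings of $S$-integers with $|S|>1$ and a non-complex place in $S$. Integrally, slope $\tfrac23$ is known for $\bF_2$ \cite{GKRW3}, and for Euclidean domains such that $\cO/2$ is additively generated by the units of $\cO$ \cite[Theorem C]{KMP}.

\subsection{The homological stability statements}

\begin{thm}\label{thm:Integral}
For every Dedekind domain $\cO$ we have
$$H_d(\GL(M\oplus L),\GL(M))=0\quad\text{ for }3d<2\,\rk(M)-2.$$
If $\cO$ is a PID then this holds for $3d<2\,\rk(M)-1$. If $\cO$ is a PID with at most one ideal of index $2$ then it holds for $3d<2\,\rk(M)$.
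\end{thm}

\begin{thm}\label{thm:SlopeOne}
For every Dedekind domain $\cO$ and every $d<\rk(M)$, the group $H_d(\GL(M\oplus L),\GL(M))$ is annihilated by a power of $2$. In particular
$$H_d(\GL(M\oplus L),\GL(M);\bZ[\tfrac12])=0\quad\text{ for }d<\rk(M).$$
If the elements $u-1$ with $u\in\cO^\times$ generate the unit ideal, then this vanishing holds with integer coefficients.
\end{thm}

\begin{cor}\label{cor:Presentation}
The $A_\cO$-module $\bigoplus_{[M]}H_d(\GL(M))$ is generated in gradings $\leq\tfrac{3d+4}{2}$ and presented in gradings $\leq\tfrac{3d+7}{2}$. With $\bZ[\tfrac12]$-coefficients it is generated in gradings $\leq d+1$ and presented in gradings $\leq d+2$.
\end{cor}

\begin{rem}
In Section \ref{sec:Examples} we show that the range of Theorem \ref{thm:SlopeOne} is optimal in every degree, even rationally. The last range of Theorem \ref{thm:Integral} is also optimal, by Wang's calculations. The first range of Theorem \ref{thm:Integral} therefore has the optimal slope, and can be improved at most by replacing $\rk(M)$ with $\rk(M)+1$. We have not been able to decide whether the range $3d<2\,\rk(M)$ is valid for every Dedekind domain.
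\end{rem}

\subsection{Reductive Borel--Serre spaces}

Clausen and Jansen \cite{CJ} have defined spaces $|\RBS(M)|$ through which the map from $B\GL(M)$ to algebraic $K$-theory factors. They are stable with slope $\tfrac12$ by \cite{RW24}; see \cite{Jansen, JM} for better ranges under further hypotheses. In \cite[Remark 1.4]{RW24} slope $1$ is announced for class number $1$, and it is suggested that the same might be true in general. This is the case.

\begin{thm}\label{thm:RBS}
For every Dedekind domain $\cO$ we have
$$H_d(|\RBS(M\oplus L)|,|\RBS(M)|)=0\quad\text{ for }d<\rk(M).$$
\end{thm}

\subsection{The generic statement}

We work in the $\infty$-category of $\bN$-graded non-negative chain complexes of $k$-modules, so tensor products of such objects are derived, and we write $H_{n,d}$ for homology in grading $n$ and degree $d$. All our $E_\infty$-algebras $\gR$ are unital with $\gR(0)\simeq k$. They are thus augmented, and we put $B\gR:=k\otimes_\gR k$. The cofibre of multiplication by $\sigma\in H_{1,0}(\gR)$ on an $\gR$-module $\gY$ is written $\gY/\sigma$, and $Q^i$ denotes a Dyer--Lashof operation.

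\begin{thm}\label{thm:Generic}
Let $k=\bF_2$, and let $\gR$ be an $E_\infty$-algebra such that
\begin{enumerate}[(I)]
\item $H_{n,d}(B\gR)=0$ for $d<n$;
\item $H_{*,0}(\gR)\cong A_P$ for an abelian group $(P,\star,\sigma)$, and the induced map $H_{*,*}(B\gR)\to\Tor^{A_P}_{*,*}(k,k)$ is onto;
\item there is a $\xi\in H_{2,1}(\gR)$ with $\sigma\xi=0$ and $Q^1\sigma-\xi\in\sigma\cdot H_{1,1}(\gR)$;
\item $H_{3,1}(\gR/\sigma)=0$, and $\xi\cdot H_{2,1}(\gR)$ maps onto $H_{4,2}(\gR/\sigma)$.
\end{enumerate}
Then $H_{n,d}(\gR/\sigma)=0$ for $3d<2n-4$. If $P$ is trivial then this holds for $3d<2n-3$. If moreover $H_{4,2}(\gR/\sigma)$ is spanned by $\xi^2$ then it holds for $3d<2n-2$.
\end{thm}

There are no finiteness hypotheses: both $P$ and the dimension of $H_{2,1}(\gR)$ may be infinite. The proof uses the Hopf algebra $H_{*,*}(B\gR)$. The idea of studying stability through this Hopf algebra is due to Randal-Williams \cite{RW25}, and was applied to $\GL_n(\bF_2)$ and $\GL_n(\bZ)$ in \cite{Wang}. Our estimates are in the spirit of Adams' vanishing theorem \cite{Adams}.

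\section{Proof of Theorem \ref{thm:Generic}}\label{sec:Generic}

In this section $k=\bF_2$.

\subsection{Vanishing lines for Hopf algebras}

Hopf algebras $\Delta$ will be commutative and $\bN$-graded with $\Delta_0=k$, and comodules will be $\bN$-graded left comodules. We write $H^{s,t}(\Delta;\sM):=\mathrm{Cotor}^{s,t}_\Delta(k,\sM)$, where $t$ is the internal degree. This is a module over the commutative ring $H^{*,*}(\Delta;k)$. Juxtaposition denotes this cup product, and $\ast$ denotes the multiplication of $\Delta$.

We identify $H^{1,*}(\Delta;k)$ with the primitives of $\Delta$. If $W$ is a space of primitives then $k\oplus W\subset\Delta$ is a subcomodule, and the connecting map of $\sM\to(k\oplus W)\otimes\sM\to W\otimes\sM$ is the cup product.

A class in $H^{s,t}$ has \emph{excess} $t-3s$, and we set
$$e(\Delta;\sM):=\inf\{t-3s\mid H^{s,t}(\Delta;\sM)\neq0\}.$$

We will use two standard facts repeatedly. Firstly, if $H^{s,t}(\Delta;\sM)=0$ for $t<t_0$ and $\sM'$ is concentrated in degrees $\geq m$, then $H^{s,t}(\Delta;\sM'\otimes\sM)=0$ for $t<t_0+m$, as one sees by filtering $\sM'$ by degree. Secondly, let $\pi:\Delta\to\Delta'$ be a surjection of Hopf algebras, write $\psi$ for the coproduct, and put
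$$\sC:=\{x\in\Delta\mid(1\otimes\pi)\psi(x)=x\otimes1\},\qquad\bar\sC:=\sC/k.$$
Then $\sC$ is a subalgebra and a subcomodule of $\Delta$. As $\Delta$ is cofree over $\Delta'$ \cite[\S4]{MM}, there is a multiplicative change-of-rings isomorphism $H^{*,*}(\Delta;\sC\otimes\sM)\cong H^{*,*}(\Delta';\sM)$, and so an exact sequence
\begin{equation}\label{eq:LES}
H^{s-1,t}(\Delta;\bar\sC\otimes\sM)\overset{\partial}\to H^{s,t}(\Delta;\sM)\overset{\res}\to H^{s,t}(\Delta';\sM)\to H^{s,t}(\Delta;\bar\sC\otimes\sM).
\end{equation}

For the next two results we fix a surjection of Hopf algebras $\pi:\Delta\to\sA$ which is bijective in degree $1$, and we assume that all primitives of $\sA$ have degree $1$. We write $W:=H^{1,2}(\Delta;k)$.

\begin{lem}\label{lem:SquareZero}
Suppose that $ww'=0$ for all $w,w'\in W$, and let $\sZ:=k\oplus W$. Then for every $\Delta$-comodule $\sM$ we have
$$e(\Delta;\sM)\geq e(\sA;\sM)-1\quad\text{and}\quad e(\Delta;\sZ\otimes\sM)\geq e(\sA;\sM).$$
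\end{lem}

\begin{proof}
Let $\sC$ be associated to $\pi$. The assumptions on $\pi$ give $\sC_1=0$ and $\sC_2=W$, so $\sZ=\sC_{\leq2}$. We first describe $\sC/k$ and $\sC/\sZ$.

For $w,w'$ in a basis of $W$ there is by hypothesis a $u_{w,w'}\in\Delta_4$ with reduced coproduct $w'\otimes w$. Its image in $\sA$ is primitive, hence zero, so $u_{w,w'}\in\sC$. Sending $w\otimes1\mapsto w$ and $w\otimes w'\mapsto u_{w,w'}$ defines a comodule map $W\otimes\sZ\to\sC/k$, where $W$ has the trivial coaction. This map is injective, because the coproduct recovers $w'\otimes w$. Its cokernel is concentrated in degrees $\geq3$.

The multiplication $\sC_{\leq3}\otimes\sZ\to\sC$ induces a comodule map
$$\sC_3\otimes\sZ=(\sC_{\leq3}/\sZ)\otimes\sZ\lra\sC/(\sZ\ast\sZ).$$
This is injective too. Indeed $\sZ\ast\sZ$ lies in even degrees, and as $\sC_1=0$ the component of $\psi(c\ast w)$ in $\Delta_2\otimes\sC_3$ is $w\otimes c$ for $c\in\sC_3$ and $w\in W$. So $\sC/\sZ$ has a three-step filtration in which one quotient is $\sC_3\otimes\sZ$ and the other two are concentrated in degrees $\geq4$.

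Let $x\leq e(\sA;\sM)$ be an integer. We prove by induction on $s$ that
\begin{enumerate}[(a)]
\item $H^{s,t}(\Delta;\sM)=0$ for $t<3s+x-1$, and
\item $H^{s,t}(\Delta;\sZ\otimes\sM)=0$ for $t<3s+x$,
\end{enumerate}
both being trivial for $s<0$. We know that $H^{s,t}(\Delta;\sC\otimes\sM)=0$ for $t<3s+x$. By the inductive hypothesis, $H^{s-1,t}(\Delta;\sC/k\otimes\sM)$ vanishes for
$$t<3(s-1)+\min\{2+x,\;3+(x-1)\}=3s+x-1,$$
which gives (a). Likewise $H^{s-1,t}(\Delta;\sC/\sZ\otimes\sM)$ vanishes for
$$t<3(s-1)+\min\{3+x,\;4+(x-1)\}=3s+x,$$
which gives (b).
\end{proof}

\begin{prop}\label{prop:Hopf}
Suppose that there are $\sigma\in\Delta_1$ and $\eta\in W$ with
$$W\cdot W\subset\eta W+\sigma H^{1,3}(\Delta;k)\quad\text{and}\quad\eta^3\in\sigma^2H^{1,4}(\Delta;k).$$
Then $e(\Delta;\sM)\geq e(\sA;\sM)-3$ for every $\Delta$-comodule $\sM$. If in addition $W\cdot W\subset k\eta^2+\sigma H^{1,3}(\Delta;k)$, then $e(\Delta;\sM)\geq e(\sA;\sM)-2$.
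\end{prop}

\begin{proof}
Divide $\Delta$ by the ideal generated by its primitives of degree $3$, then divide the result by the ideal generated by its primitives of degree $4$, and so on. This gives a quotient Hopf algebra $\Delta^\circ$ which agrees with $\Delta$ in degrees $\leq2$, has no primitives of degree $\geq3$, and through which $\pi$ factors. The comodule $\bar\sC$ associated to $\Delta\to\Delta^\circ$ lies in degrees $\geq3$, so \eqref{eq:LES} and induction on $s$ give $e(\Delta;\sM)\geq e(\Delta^\circ;\sM)$. We may therefore replace $\Delta$ by $\Delta^\circ$. Then $W\cdot W\subset\eta W$ and $\eta^3=0$. Also $\eta\ast\eta=0$, as it is a primitive of degree $4$.

If $\eta=0$ then Lemma \ref{lem:SquareZero} finishes the proof. Otherwise $\sY:=k\oplus k\eta$ is a Hopf subalgebra, and is the algebra $\sC$ associated to $\Delta\to\Delta':=\Delta/(\eta)$. So \eqref{eq:LES} takes the form
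$$H^{s-1,t-2}(\Delta;\sM)\overset{\eta}\lra H^{s,t}(\Delta;\sM)\overset{\res}\lra H^{s,t}(\Delta';\sM)\overset{\tau}\lra H^{s,t-2}(\Delta;\sM)\overset{\eta}\lra\cdots.$$
The primitives of $\Delta'$ in degree $2$ are $W/k\eta$, and their products vanish, so Lemma \ref{lem:SquareZero} applies to $\Delta'\to\sA$. Let $x\leq e(\sA;\sM)$ be an integer, so that $e(\Delta';\sM)\geq x-1$. Every class in $H^{*,*}(\Delta;\sM)$ of excess $\leq x-2$ is then $\eta$ times a class of excess one greater. Thus classes of excess $\leq x-4$ are divisible by $\eta^3=0$. This proves the first claim.

For the second, a class of excess $x-3$ has the form $\eta^2y$ with $y$ of excess $x-1$. By the second inequality of Lemma \ref{lem:SquareZero} we may write $\res(y)=\sum_i\res(w_i)z_i$, with $w_i\in W$ and with $z_i\in H^{*,*}(\Delta';\sM)$ of excess $x$. As $\eta W\subset k\eta^2$, after adding multiples of $\eta$ to the $w_i$ we may suppose that $\eta w_i=0$. Then $w_i=\tau(u_i)$ for some $u_i\in H^{1,4}(\Delta';k)$.

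The operator $D:=\res\circ\tau$ is induced by the comodule map $\sY\to\sY$ sending $\eta\mapsto1$ and $1\mapsto0$. This is a derivation of $\sY$, so $D$ satisfies the Leibniz rule. The classes $Dz_i$ have excess $x-2$, so vanish. Therefore $\res(y)=D(\sum_iu_iz_i)$, and so $y=\tau(\sum_iu_iz_i)+\eta y'$ for some $y'$. It follows that $\eta^2y=\eta^3y'=0$.
\end{proof}

\subsection{The descent spectral sequence}\label{sec:SS}

Let $\gR$ satisfy (I). Then $\Delta:=H_{*,*}(B\gR)$ is a commutative Hopf algebra, and for an $\gR$-module $\gY$ the homology of $k\otimes_\gR\gY$ is a $\Delta$-comodule. The coproduct and coaction are given by deconcatenation in the bar complex.

Give a class of bidegree $(n,d)$ in these groups the \emph{weight} $j:=d-n$, and suppose that $H_{*,*}(k\otimes_\gR\gY)$, like $\Delta$, lies in weights $\geq0$. The Adams spectral sequence for the map $\gR\to k$ has the form
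$$E_2^{s,n,j}(\gY)=\mathrm{Cotor}^s_\Delta\big(k,H_{*,*}(k\otimes_\gR\gY)\big)_{n,j}\Longrightarrow H_{n,n+j-s}(\gY),$$
with differentials $d_r:E_r^{s,n,j}\to E_r^{s+r,n,j+r-1}$. It is multiplicative. It converges because the $s$th tensor power over $\gR$ of the augmentation ideal vanishes in gradings $<s$.

Nothing in weight $0$ is hit by a differential $d_r$ with $r\geq2$. There is thus a natural multiplicative edge map
$$\varepsilon:H_{n,d}(\gY)\lra E_2^{n-d,n,0}(\gY),$$
whose image consists of the permanent cycles.

\subsection{Completing the proof}

Give $\Delta$ the single grading $t:=n+3j$. A class in $E_2^{s,n,j}$ contributing to $H_{n,d}$ then has excess $3d-2n$. Write $\sigma$ also for $\varepsilon(\sigma)\in\Delta_1$, and put $\eta:=\varepsilon(\xi)\in W$. The comodule associated to $\gR/\sigma$ is $\sN:=k\oplus k\sigma$. We must show that $e(\Delta;\sN)$ is at least $-4$, $-3$, or $-2$ in the three respective cases.

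Let $\sA:=\Tor^{A_P}_{*,*}(k,k)$. By (II) the map $\pi:\Delta\to\sA$ is onto, and it is bijective in degree $1$. As $A_P$ is Koszul \cite[Corollary 2.2]{RW24}, the Hopf algebra $\sA$ lies in weight $0$, so the spectral sequences for the $A_P$-modules $A_P$ and $A_P/\sigma$ collapse. Hence the primitives of $\sA$ have degree $1$, and
\begin{equation}\label{eq:Base}
H^{s,t}(\sA;\sN)=0\quad\text{unless }(s,t)=(0,0)\text{ or }(1,1).
\end{equation}
The second case does not occur if $P$ is trivial.

\begin{lem}\label{lem:LowCotor}
We have $H^{2,3}(\Delta;\sN)=0$, and $\eta W$ maps onto $H^{2,4}(\Delta;\sN)$. If $\xi^2$ spans $H_{4,2}(\gR/\sigma)$ then $\eta^2$ spans $H^{2,4}(\Delta;\sN)$.
\end{lem}

\begin{proof}
As $E_2^{s,n,j}=0$ for $s>n$, these groups are $E_2^{2,3,0}(\gR/\sigma)$ and $E_2^{2,4,0}(\gR/\sigma)$. By (IV) it suffices to show that they consist of permanent cycles. The only possible target of a differential is $E_2^{4,4,1}(\gR/\sigma)$. The cobar complex shows that this is spanned by the images of products of four primitives with $n=1$, three of which have weight $0$. By the relations in $A_P$ such a product is divisible by $\sigma$ in $H^{*,*}(\Delta;k)$, so its image is zero.
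\end{proof}

The kernel of $H^{2,4}(\Delta;k)\to H^{2,4}(\Delta;\sN)$ is $\sigma H^{1,3}(\Delta;k)$, so the lemma gives $W\cdot W\subset\eta W+\sigma H^{1,3}(\Delta;k)$. In the last case of the theorem we may replace $\eta W$ by $k\eta^2$. By (III) and the Cartan formula we have, as in \cite{GKRW3},
$$0=Q^2(\sigma\xi)=\sigma^2Q^2\xi+(Q^1\sigma)\xi^2=\sigma^2Q^2\xi+\xi^3.$$
Applying $\varepsilon$ gives $\eta^3\in\sigma^2H^{1,4}(\Delta;k)$. So Proposition \ref{prop:Hopf} applies. If $P$ is trivial then $e(\sA;\sN)=0$, and we are done.

For general $P$ we instead apply the proposition to $\sM:=\bar\sC\otimes\sN$, where $\sC$ is associated to $\pi$. We claim that $e(\sA;\sM)\geq2$. The comodule $\sM$ lies in degrees $\geq2$, and $H^{s,*}(\sA;\sM)=0$ for $s\geq2$ by \eqref{eq:Base}. It remains to show that $H^{1,t}(\sA;\sM)=0$ for $t=3,4$.

For these $t$ the map $\res:H^{1,t}(\Delta;\sM)\to H^{1,t}(\sA;\sM)$ is onto by \eqref{eq:LES}, because $\bar\sC\otimes\sM$ lies in degrees $\geq4$. The map $\partial:H^{1,t}(\Delta;\sM)\to H^{2,t}(\Delta;\sN)$ is injective by \eqref{eq:Base}. Furthermore $\partial$ is linear over $H^{*,*}(\Delta;k)$, and sends $w\otimes1\in H^{0,2}(\Delta;\sM)$ to the image of $w\in W$. So Lemma \ref{lem:LowCotor} gives $H^{1,3}(\Delta;\sM)=0$ and $H^{1,4}(\Delta;\sM)=\eta H^{0,2}(\Delta;\sM)$. As $\pi(\eta)=0$, the claim follows.

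Proposition \ref{prop:Hopf} now gives $e(\Delta;\sM)\geq-1$, and then \eqref{eq:LES} and \eqref{eq:Base} give $e(\Delta;\sN)\geq\min\{-1-3,-2\}=-4$. \qed

\section{Application to Dedekind domains: Proofs of Theorems \ref{thm:Integral} and \ref{thm:SlopeOne}}

Tensoring with $L^{-1}$ reduces all our statements to the case $L=\cO$. In this section $k$ is $\bZ$ or $\bF_2$.

\subsection{Bar constructions}

Write $\gY[a,b]$ for the shift with $H_{n,d}(\gY[a,b])=H_{n-a,d-b}(\gY)$. Say that $\gY$ is \emph{$c$-connective} if $H_{n,d}(\gY)=0$ for $d<n+c$.

Let $\mathfrak a\subset\cO$ be the ideal generated by the elements $u-1$ for $u\in\cO^\times$. Put $m:=1$ if $\mathfrak a=\cO$ and $m:=2$ otherwise, so that $m\in\mathfrak a$ in either case. Call an abelian group \emph{negligible} if some power of $m$ annihilates it, and say that $\gY$ is \emph{almost $c$-connective} if $H_{n,d}(\gY)$ is negligible for $d<n+c$. By the K\"unneth theorem both kinds of connectivity add under tensor products.

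If $\gY$ and $\gY'$ are modules over an $E_\infty$-algebra $\gR$, then filtering $\gY$ by its grading gives a filtration of $\gY\otimes_\gR\gY'$, finite in each grading, with
\begin{equation}\label{eq:Gr}
\mathrm{gr}(\gY\otimes_\gR\gY')\simeq\gY\otimes(k\otimes_\gR\gY').
\end{equation}
The following is a version of the comparison between algebra cells and module cells in \cite[\S15]{GKRW1}.

\begin{lem}\label{lem:Cells}
Let $\gR\to\gS$ be a map of $E_\infty$-algebras and let $c\geq0$. If $B\gR$ is $0$-connective and the cofibre $B\gS/B\gR$ is (almost) $(c+1)$-connective, then $k\otimes_\gR(\gS/\gR)$ is (almost) $c$-connective.
\end{lem}

\begin{proof}
The object in question is the augmentation ideal $\gQ_+$ of the $E_\infty$-algebra $\gQ:=k\otimes_\gR\gS$. The functor $B$ is suspension in augmented $E_\infty$-algebras, so it preserves pushouts, and $B\gQ\simeq k\otimes_{B\gR}B\gS$. Thus $(B\gQ)_+\simeq k\otimes_{B\gR}(B\gS/B\gR)$, and the bar filtration shows that this is (almost) $(c+1)$-connective.

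On the other hand $(B\gQ)_+$ has an increasing filtration with quotients $(\Sigma\gQ_+)^{\otimes q}$ for $q\geq1$. Suppose that $\gQ_+$ is (almost) $c$-connective in gradings $<n$. As $\gQ_+(0)\simeq0$, the quotients with $q\geq2$ are then (almost) $(c+2)$-connective in grading $n$. So $\Sigma\gQ_+$ is (almost) $(c+1)$-connective in grading $n$, and we conclude by induction.
\end{proof}

Consider functors from the groupoid of finitely-generated projective $\cO$-modules to chain complexes, with Day convolution for $\oplus$. Taking homotopy orbits,
$$G\longmapsto G_h:=\bigoplus_{[M]}G(M)_{h\GL(M)},$$
is a symmetric monoidal colimit-preserving functor to complexes graded by rank. The constant functor $\underline k$ is a commutative algebra, and from now on $\gR:=\underline k_h$. For $n\geq2$ we have
$$H_{n,d}(\gR/\sigma)=\bigoplus_{\rk(M)=n-1}H_d(\GL(M\oplus\cO),\GL(M);k).$$

In degree $q$ the bar complex $(B\underline k)(M)$ has as basis the ordered splittings of $M$ into $q$ non-zero summands. Charney's theorem \cite[Theorem 1.1]{Charney} says that its homology is concentrated in degree $\rk(M)$, where it is the split Steinberg module $\widetilde\St(M)$ (with coefficients in $k$). So $B\gR$ is $0$-connective, which is axiom (I).

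\subsection{Affine groups}

Put $U_p(M):=\Hom(M,\cO^p)$. As $U_p$ sends direct sums to products, the functor $M\mapsto k[BU_p(M)]$ is symmetric monoidal, and in particular is a commutative algebra for Day convolution. Its homotopy orbits form an $E_\infty$-algebra
$$\gS_p=\bigoplus_{[M]}k[B(U_p(M)\rtimes\GL(M))]$$
under $\gR$. Let $\gT_p$ be the $\gR$-module $\gS_p/\gR$.

\begin{lem}\label{lem:Affine}
The object $k\otimes_\gR\gT_p$ vanishes in grading $0$, is $0$-connective, and is almost $1$-connective.
\end{lem}

\begin{proof}
The first claim is clear. The bar construction of $M\mapsto k[BU_p(M)]$ is $M\mapsto(B\underline k)(M)\otimes k[BU_p(M)]$. Writing $\widetilde k[-]$ for reduced chains, we therefore have
$$H_{n,d}(B\gS_p/B\gR)=\bigoplus_{\rk(M)=n}H_{d-n}\big(\GL(M);\widetilde\St(M)\otimes\widetilde k[BU_p(M)]\big).$$
This vanishes for $d\leq n$. For $d=n+1$ it is the sum of the $\cO$-modules $(\widetilde\St(M)\otimes_\bZ U_p(M))_{\GL(M)}$. A scalar $u\in\cO^\times\subset\GL(M)$ acts trivially on $\widetilde\St(M)$ and by $u^{-1}$ on $U_p(M)$, so these coinvariants are annihilated by $\mathfrak a$, and hence by $m$. Now apply Lemma \ref{lem:Cells} with $c=0$ and with $c=1$.
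\end{proof}

\subsection{Unimodular sequences}

A sequence of $p$ vectors in $M$ is \emph{unimodular} if the associated map $\cO^p\to M$ is split injective. Let $C(M)$ be the chain complex whose basis in degree $p\geq0$ consists of the unimodular sequences of length $p$, with differential the alternating sum of omitting a vector. We need its connectivity for all projective $M$. The argument is van der Kallen's \cite[\S2]{vdK}. We include it because for non-free $M$ the version in \cite{Friedrich} gives one degree less than we require.

\begin{lem}\label{lem:StableRange}
Let $\rk(M)\geq2$, let $F$ be a finitely-generated free module, and let $(v,x)\in M\oplus F$ be unimodular. Then $v+\phi(x)$ is unimodular for some $\phi:F\to M$.
\end{lem}

\begin{proof}
We may change $v$ by any element of $\mathfrak bM$, where $\mathfrak b$ is the ideal generated by the coordinates of $x$, and we must make it non-zero modulo every maximal ideal. This is automatic at those containing $\mathfrak b$, so we may suppose that $\mathfrak b\neq0$. Write $M=M_1\oplus M_2$ with both summands non-zero, and first arrange that $v_1\neq0$. Then $v_1$ vanishes modulo only finitely many maximal ideals. By the Chinese remainder theorem we can arrange that $v_2$ is non-zero modulo those of them which do not contain $\mathfrak b$.
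\end{proof}

\begin{lem}\label{lem:Connectivity}
We have $H_d(C(M))=0$ for $d<\rk(M)-1$.
\end{lem}

\begin{proof}
Let $n=\rk(M)$, let $F$ be finitely-generated and free, and consider the simplicial complex of unimodular subsets of $E:=M\oplus F$. For a simplex $v$ with $l\geq0$ vertices and a subset $S\subset E$, let $\cL(S,v)$ be the full subcomplex of the link of $v$ on the vertices lying in $S$. We prove by induction on $n$ that
\begin{enumerate}
\item[($a_n$)] $\cL(M,v)$ is $(n-l-3)$-connected, and
\item[($b_n$)] $\cL(M\cup(M+e),v)$ is $(n-l-2)$-connected if $e$ is a basis vector of $F$.
\end{enumerate}
We use the usual link argument. Namely, let $Y'\subset Y$ be a full subcomplex, and suppose that $\mathrm{Lk}(w)\cap Y'$ is $(c-j)$-connected for each simplex $w$ with $j\geq1$ vertices, none of them in $Y'$. Then the pair $(Y,Y')$ is $c$-connected.

Statement ($a_n$) is vacuous unless $n\geq2$. In that case write $M=M'\oplus\cO f$ and put $S=M'\cup(M'+f)$. By ($b_{n-1}$) the complex $\cL(S,v\cup w)$ is $(n-l-j-3)$-connected whenever $w$ is a simplex of the link of $v$ with $j\geq0$ vertices. The link argument with $Y'=\cL(S,v)$ gives ($a_n$).

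For ($b_n$) with $l=0$, take $Y'=\cL(M,\emptyset)$. If $w\subset M+e$ has $j\geq1$ vertices then $E/\cO w_1\cong M\oplus F/\cO e$, and ($a_n$) applied in this quotient shows that $\cL(M,w)$ is $(n-j-2)$-connected. So the pair is $(n-2)$-connected. As $Y'$ lies in the star of $e$, the claim follows.

For $l\geq1$, statement ($b_n$) is vacuous unless $n\geq2$. The automorphisms $(y,x)\mapsto(y+\phi(x),x)$ of $E$ preserve $M$ and $M+e$, so by Lemma \ref{lem:StableRange} we may assume that the $M$-component $f$ of $v_1$ is unimodular. Write $M=M'\oplus\cO f$ and put $S=M'\cup(M'+e)$. Applying ($b_{n-1}$) in $E/\cO v_1\cong M'\oplus F$ shows that $\cL(S,v\cup w)$ is $(n-l-j-2)$-connected for $j\geq0$, and the link argument gives ($b_n$).

For $F=0$, statement ($a_n$) says that the complex of unimodular subsets of $M$ is weakly Cohen--Macaulay of dimension $n-2$. Its semi-simplicial set of ordered simplices is then $(n-3)$-connected by \cite[Proposition 2.14]{RWW}, as required.
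\end{proof}

Inclusions of summands make $C$ into a $\underline k$-module. Thus $\gK:=C_h$ is an $\gR$-module, and it is $(-1)$-connective by Lemma \ref{lem:Connectivity}.

\begin{prop}\label{prop:Cofibre}
There is a cofibre sequence of $\gR$-modules
$$\bigoplus_{i\geq0}(\gR/\sigma)[2i,2i]\lra\gK\lra\gJ,$$
in which $\gJ$ has an increasing filtration with quotients $\gT_p[p,p]$ for $p\geq1$. In particular, for $d<n-1$ the connecting map gives a surjection $H_{n,d+1}(\gJ)\to H_{n,d}(\gR/\sigma)$.
\end{prop}

\begin{proof}
Filter $C$ by degree. A module equipped with a unimodular sequence of length $p$ is isomorphic to some $M\oplus\cO^p$ with its standard sequence, and this has automorphism group $U_p(M)\rtimes\GL(M)$. This description is compatible with adding a further summand, so the $p$th filtration quotient of $\gK$ is the $\gR$-module $\gS_p[p,p]$.

We now use the cycles of Nesterenko and Suslin \cite{NS}. The chain
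$$\beta:=(e_1,e_2)+(e_2,e_1+e_2)-(e_1,e_1+e_2)\in C_2(\cO^2)$$
is a cycle. Let $x_{2i}\in C_{2i}(\cO^{2i})$ be the concatenation of $i$ copies of $\beta$ in successive pairs of coordinates. Let $x_{2i+1}\in C_{2i+1}(\cO\oplus\cO^{2i})$ be obtained from $x_{2i}$ by putting the new basis vector in front. Then $x_{2i}$ is a cycle, the boundary of $x_{2i+1}$ is the image of $x_{2i}$, and the coefficients of each $x_p$ sum to $1$.

Let $G$ be the complex of $\underline k$-modules in which $G_p$ is free on one element $g_p\in G_p(\cO^p)$, where $g_{2i}$ is a cycle and the boundary of $g_{2i+1}$ is the image of $g_{2i}$. Then $G_h\simeq\bigoplus_i(\gR/\sigma)[2i,2i]$, and $g_p\mapsto x_p$ defines a filtered map $G\to C$. On $p$th filtration quotients it induces an $\gR$-module map $\gR[p,p]\to\gS_p[p,p]$ which sends $1$ to $1\in H_{0,0}(\gS_p)=k$. This map is therefore homotopic to the standard one, and has cofibre $\gT_p[p,p]$.
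\end{proof}

\subsection{Proof of Theorem \ref{thm:SlopeOne}}

Take $k=\bZ$. We show by induction on $d$ that $H_{n,d}(\gR/\sigma)$ is negligible for $d<n-1$. By Proposition \ref{prop:Cofibre} it is enough to show that $H_{n,d+1}(\gJ)$ is negligible.

By Lemma \ref{lem:Affine}, the group $H_{a,b}(k\otimes_\gR\gJ)$ is negligible unless $a\geq2$ and $b\geq a+1$. Let $n'>n$. We have $\gJ/\sigma=(\gR/\sigma)\otimes_\gR\gJ$, so by \eqref{eq:Gr} the group $H_{n',d+2}(\gJ/\sigma)$ is built from finitely many subquotients of tensor and torsion products of
$$H_{n'-a,d'}(\gR/\sigma)\quad\text{and}\quad H_{a,b}(k\otimes_\gR\gJ),\qquad\text{with }d'+b\leq d+2.$$
If the second factor is not negligible then $d'\leq d-1$ and
$$d'\leq d+1-a<n-a\leq(n'-a)-1,$$
so the first factor is negligible by induction. Thus $H_{n',d+2}(\gJ/\sigma)$ is negligible for every $n'>n$. Each of the maps
$$H_{n,d+1}(\gJ)\overset{\sigma}\lra H_{n+1,d+1}(\gJ)\overset{\sigma}\lra H_{n+2,d+1}(\gJ)\lra\cdots$$
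therefore has negligible kernel. These groups are eventually zero, because in any fixed degree the homology of $\gK$ and of $\gR/\sigma$ vanishes in large gradings, the latter by \cite{Charney} or \cite[Theorem 1.1]{RW24}. Hence $H_{n,d+1}(\gJ)$ is negligible. \qed

\subsection{Verifying axioms (II), (III), and (IV)}

Take $k=\bF_2$, and write $\St(M)$ for the Steinberg module. In bidegree $(n,n)$ the map in (II) factors as
\begin{equation}\label{eq:Steinberg}
\bigoplus_{\rk(M)=n}\widetilde\St(M)_{\GL(M)}\lra\bigoplus_{\rk(M)=n}\St(M)_{\GL(M)}\lra\Tor^{A_\cO}_{n,n}(k,k).
\end{equation}
Armeanu and Miller \cite[Theorem 1.1]{AM} have shown that $\widetilde\St(M)\to\St(M)$ is onto for every $M$. The second map is onto by \cite[Theorem 3.5]{RW24}, which rests on work of Church, Farb, and Putman \cite{CFP}. As $A_\cO$ is Koszul, this proves (II).

Given a decomposition of a module into rank $1$ summands $L_i$, write $e_{ij}(a):=1+a$ for $a\in\Hom(L_j,L_i)$. With $[g,h]=ghg^{-1}h^{-1}$ we have $[e_{il}(a),e_{lj}(b)]=e_{ij}(ab)$ for distinct $i,j,l$, and such products $ab$ generate the group $\Hom(L_j,L_i)$.

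Let $\xi\in H_1(\GL_2(\cO);k)$ be the class of $e_{12}(1)$. This matrix is a commutator in $\GL_3(\cO)$, so $\sigma\xi=0$. The class $Q^1\sigma$ is represented by the transposition
\begin{equation}\label{eq:Transposition}
\begin{pmatrix}0&1\\1&0\end{pmatrix}=e_{12}(1)e_{21}(-1)e_{12}(1)\begin{pmatrix}-1&0\\0&1\end{pmatrix},
\end{equation}
so it agrees with $\xi$ modulo $\sigma$. This proves (III).

For (IV) we need two calculations. They are variants of those made by van der Kallen and Stein \cite{vdKS} for the Schur multipliers of Steinberg groups.

\begin{lem}\label{lem:H1}
Let $M=L_1\oplus L_2\oplus L_3$ with $L_3=\cO$. Then $H_1(\GL(M);M/2)$ is spanned by the cycles $[e_{ij}(a)]\otimes v$ with $v\in L_l$ and $\{i,j,l\}=\{1,2,3\}$.
\end{lem}

\begin{proof}
A linear form on this group is represented by a function $c:\GL(M)\times M\to\bF_2$ which is additive in the second variable and satisfies
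$$c(gh,v)=c(g,hv)+c(h,v).$$
Suppose that $c(e_{ij}(a),v)=0$ whenever $v\in L_l$. We must show that $c$ is a coboundary.

If $v\in L_i$ then $c(-,v)$ is a homomorphism on the stabiliser of $v$, in which $e_{ij}(a)$ is a product of commutators. So $c(e_{ij}(a),v)=0$ in this case too. It follows that for $v\in L_j$ the function $c(e_{ij}(a),v)$ is additive in $a$. Evaluating $c$ on $e_{il}(a)e_{lj}(b)=e_{ij}(ab)e_{lj}(b)e_{il}(a)$ and $v\in L_j$ gives
$$c(e_{ij}(ab),v)=c(e_{il}(a),bv).$$
The right-hand side does not change when a scalar is moved from $b$ to $v$. So $(a,v)\mapsto c(e_{ij}(a),v)$ factors through an additive map $\phi_{ij}$ on $\Hom(L_j,L_i)\otimes_\cO L_j=L_i$. The same identity shows that $\phi_{ij}=\phi_{il}$, so these maps assemble to $\phi:M\to\bF_2$. After subtracting the coboundary $\phi(gv-v)$, we may suppose that $c$ vanishes on the group $E$ generated by the $e_{ij}(a)$.

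The group $E$ is generated by $\Hom(L_3,L_1\oplus L_2)$ and $\Hom(L_1\oplus L_2,L_3)$, so it is normalised by $\GL(L_1\oplus L_2)$. It acts transitively on unimodular vectors: use Lemma \ref{lem:StableRange} to make the component in $L_1\oplus L_2$ unimodular, then make the last coordinate $1$, and then clear the others. Hence $\GL(M)=E\cdot\GL(L_1\oplus L_2)$, and $E$ is normal. For $g\in\GL(M)$ and $h\in E$ we now have
$$c(g,hv)=c(gh,v)=c((ghg^{-1})g,v)=c(g,v).$$
As the coinvariants $M_E$ vanish, $c=0$.
\end{proof}

For commuting elements $g,h$ of a group, write $\{g,h\}\in H_2(-;\bF_2)$ for the class of the associated torus. It is symmetric, and is a homomorphism in $g$ on the centraliser of $h$.

\begin{lem}\label{lem:AxiomIV}
Axiom (IV) holds. If $\cO$ is a PID with at most one ideal of index $2$, then $H_{4,2}(\gR/\sigma)$ is spanned by $\xi^2$.
\end{lem}

\begin{proof}
We have $H_{*,0}(\gT_p)=0$. We also have $H_{2,1}(\gT_p)=0$, because $U_p(M)_{\GL(M)}=0$ for $\rk(M)\geq2$. So Proposition \ref{prop:Cofibre} shows that $H_{3,1}(\gR/\sigma)=0$, and that $H_{3,2}(\gT_1)$ maps onto $H_{4,2}(\gR/\sigma)$. The latter map is the sum, over $M$ of rank $3$, of the maps
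$$H_2(U\rtimes\GL(M),\GL(M);k)\lra H_2(\GL(M\oplus\cO),\GL(M);k)$$
induced by inclusion, where $U=U_1(M)$ is the dual of $M$.

Write $M=L'\oplus\cO\oplus\cO$, and decompose $U$ accordingly. The coinvariants of $U\otimes_\bZ U$ vanish, because $(e_{il}(a)-1)(u_l\otimes u_j)=au_l\otimes u_j$ for $l\notin\{i,j\}$. The group $H_2(U;k)$ is an extension of the $2$-torsion of $U$, which is $0$ or $U$, by $\Lambda^2_\bZ U\otimes k$, so its coinvariants vanish too. The source of the displayed map therefore injects into $H_1(\GL(M);U/2)$. By Lemma \ref{lem:H1}, applied to $U$, we deduce that the target is spanned by classes $\{e_{ij}(a),e_{lr}(b)\}$ with $i,j,l,r$ distinct.

Three of the four summands of $M\oplus\cO$ are $\cO$. After renumbering, each such class is thus of the form $\{e_{12}(a),e_{34}(b)\}$ with $L_2=L_3=\cO$. Axiom (IV) will follow from the identity
\begin{equation}\label{eq:Slide}
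\{e_{12}(a),e_{34}(b)\}=\{e_{14}(ab),e_{32}(1)\},
\end{equation}
whose right-hand side is a multiple of $\xi$.

Identities in $H_2(-;\bF_2)$ may be checked on central extensions by $\bF_2$. In such an extension write $\langle g,h\rangle$ for the commutator of any lifts of $g$ and $h$. If $g$ and $h$ commute then this is the value of the extension on $\{g,h\}$. Note that $\{e_{14}(a),e_{34}(b)\}=0$ for all $a$ and $b$, since $e_{14}(a)$ is a product of commutators $[e_{12}(a'),e_{24}(a'')]$ in the centraliser of $e_{34}(b)$. Likewise $\{e_{14}(a),e_{24}(b)\}=0$.

Now $z:=\langle e_{32}(1),e_{24}(b)\rangle$ is a lift of $e_{34}(b)$, and conjugating it by $e_{12}(a)$ gives
$$\langle e_{12}(a),e_{34}(b)\rangle\,z=\langle e_{32}(1),e_{14}(ab)e_{24}(b)\rangle=\langle e_{32}(1),e_{14}(ab)\rangle\,z.$$
This proves \eqref{eq:Slide}.

Let $\cO$ be a PID. A linear form on $H_{4,2}(\gR/\sigma)$ gives a central extension of $\GL_4(\cO)$ which splits over $\GL_3(\cO)$, and hence over its conjugates. Put $\theta(a):=\langle e_{12}(a),e_{34}(1)\rangle$. This is a homomorphism in $a$, and by \eqref{eq:Slide} we have $\langle e_{ij}(a),e_{lr}(b)\rangle=\theta(ab)$ for distinct indices. Thus $\theta$ determines the linear form.

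Define lifts $x^l_{ij}(a):=\langle e_{il}(a),e_{lj}(1)\rangle$ of $e_{ij}(a)$. The splittings show that $\langle e_{il}(a),e_{lj}(b)\rangle=x^l_{ij}(ab)$. Conjugation by the transposition of $l$ and $r$ sends $x^l_{ij}(a)$ to $x^r_{ij}(a)$. In \eqref{eq:Transposition} each of the three elementary factors contributes $\theta(a)$ to this conjugation, and the diagonal factor contributes nothing, as $e_{ij}(a)$ is a commutator in its centraliser. So $x^r_{ij}(a)=\theta(a)x^l_{ij}(a)$.

Conjugating $x^3_{24}(b)=\langle e_{23}(b),e_{34}(1)\rangle$ by $e_{12}(a)$ gives
$$x^2_{14}(ab)\,x^3_{24}(b)=\langle e_{13}(ab)e_{23}(b),e_{34}(1)\rangle=\theta(ab^2)\,x^3_{24}(b)\,x^3_{14}(ab),$$
and therefore $\theta(ab)=\theta(ab^2)$. So $\theta$ factors through the quotient of $\cO$ by the ideal generated by all $b^2-b$. This is a Boolean ring whose maximal ideals correspond to the ideals of index $2$ in $\cO$. If there is at most one of these then the quotient is $0$ or $\bF_2$, and the linear form is determined by its value $\theta(1)$ on $\xi^2$.
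\end{proof}

\subsection{Proofs of Theorem \ref{thm:Integral} and Corollary \ref{cor:Presentation}}

Theorem \ref{thm:Generic}, with $n=\rk(M)+1$, now gives the three ranges of Theorem \ref{thm:Integral} with $\bF_2$-coefficients. In these ranges the integral relative homology group is therefore $2$-divisible. It is also annihilated by a power of $2$, by Theorem \ref{thm:SlopeOne}, so it is zero. This proves Theorem \ref{thm:Integral}.

For the corollary let $k$ be $\bZ$ or $\bZ[\tfrac12]$, and put $A=A_\cO$ and $H=H_{*,d}(\gR)$. Then $\Tor_0^A(A/\sigma,H)$ is a subgroup of $H_{*,d}(\gR/\sigma)$, and $\Tor_1^A(A/\sigma,H)$ is a quotient of $H_{*,d+1}(\gR/\sigma)$. The first surjects onto $\Tor^A_0(k,H)$, which bounds the generators. The kernel $V$ of $A/\sigma\to k$ is a trivial $A$-module in grading $1$, so there is an exact sequence
$$\Tor_1^A(A/\sigma,H)\lra\Tor_1^A(k,H)\lra V\otimes\Tor_0^A(k,H),$$
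which bounds the relations. \qed

\section{Proof of Theorem \ref{thm:RBS}}

We use the following results of Jansen \cite{Jansen}, in the form given in \cite[\S\S3.2--3.3]{RW24}. There is an $E_\infty$-algebra $\gR'\simeq\bigoplus_{[M]}k[|\RBS(M)|]$, with an $E_\infty$-map $\gR\to\gR'$, such that
$$H_{n,d}(B\gR')\cong\bigoplus_{\rk(M)=n}H_{d-n}(\GL(M);\St(M)).$$
In bidegree $(n,n)$ the map $B\gR\to B\gR'$ induces the first map of \eqref{eq:Steinberg}.

That map is onto, so $B\gR'/B\gR$ is $1$-connective, and $k\otimes_\gR\gR'$ is $0$-connective by Lemma \ref{lem:Cells}. By \eqref{eq:Gr} it follows that $\gK':=\gK\otimes_\gR\gR'$ is $(-1)$-connective. In the same way, Theorem \ref{thm:SlopeOne} implies that for $k=\bZ$ the module $\gR'/\sigma=(\gR/\sigma)\otimes_\gR\gR'$ is almost $(-1)$-connective. As in the proof of Theorem \ref{thm:Integral}, it therefore suffices to show that $\gR'/\sigma$ is $(-1)$-connective for $k=\bF_2$, which we now assume.

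Let $\sD:=\bigoplus_nH_{n,n}(B\gR')$ be the weight $0$ quotient of the Hopf algebra $H_{*,*}(B\gR')$, and consider the $\sD$-comodule
$$\sK:=\bigoplus_nH_{n,n}(k\otimes_{\gR'}\gK')=\bigoplus_nH_{n,n}(k\otimes_\gR\gK).$$
Proposition \ref{prop:Cofibre} gives a comodule map $\bigoplus_{i\geq0}\sN[2i]\to\sK$, where $\sN=k\oplus k\sigma$.

\begin{lem}\label{lem:Split}
This map of $\sD$-comodules is split injective.
\end{lem}

\begin{proof}
The object $k\otimes_\gR\gK$ is the homotopy orbits of a bar complex. In bar degree $q$ its value on $M$ is the sum of the complexes $C(M')$ over splittings $M=M_1\oplus\cdots\oplus M_q\oplus M'$ with all $M_i\neq0$. Remembering only the summands $V_i:=M_{i+1}\oplus\cdots\oplus M_q\oplus M'$ maps it to the complex $\Phi(M)$ which in bar degree $q$ is
$$\bigoplus_{M=V_0\supsetneq V_1\supsetneq\cdots\supsetneq V_q}C(V_q),$$
and whose bar differential omits each of $V_1,\ldots,V_q$ in turn.

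For a fixed unimodular sequence $v$, the bar differential computes the reduced homology of the poset of proper summands of $M$ containing $v$. This poset has a least element unless $v$ is a basis of $M$. So $\Phi(M)$ has homology only in degree $n=\rk(M)$, where it is $C_n(M)$. We obtain a map
$$f:\sK\lra\sK'':=\bigoplus_{[M]}C_{\rk(M)}(M)_{\GL(M)}.$$
The target is $1$-dimensional in each grading. As the coefficients of each $x_p$ sum to $1$, the composite $\bigoplus_i\sN[2i]\to\sK\to\sK''$ is bijective. It thus suffices to show that $\ker(f)$ is a subcomodule.

Let $\Psi(M)$ be the complex of flags $M=V_0\supsetneq\cdots\supsetneq V_q=0$, whose homology is $\St(M)$ in degree $\rk(M)$. Cutting a flag at each $V=V_i$ in turn defines an equivariant chain map
$$\Phi(M)\lra\bigoplus_{V\subset M}\Psi(M/V)\otimes\Phi(V),$$
where $V$ runs over all summands. It is compatible with deconcatenation of splittings. Taking homology in degree $\rk(M)$ and then coinvariants gives a map $\psi'':\sK''\to\sD\otimes\sK''$ with $(1\otimes f)\circ\psi=\psi''\circ f$. So $\ker(f)$ is a subcomodule.
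\end{proof}

Consider the spectral sequence of Section \ref{sec:SS} for the algebra $\gR'$. We show by induction on $n$ that
$$E_2^{s,n,j}(\gR'/\sigma)=0\quad\text{ for }s\geq j+2.$$
This implies that $H_{n,d}(\gR'/\sigma)=0$ for $d<n-1$, as required.

For $j\geq1$ we use \eqref{eq:LES} for the surjection $H_{*,*}(B\gR')\to\sD$, keeping track of both gradings. The groups $H^{s,*}(\sD;\sN)$ lie in weight $0$, and $\bar\sC$ lies in positive gradings and positive weights. So $E_2^{s,n,j}$ is built from subquotients of sums of groups $E_2^{s-1,n',j'}$ with $n'<n$ and $j'<j$. These vanish by induction.

Now let $y\in E_2^{s,n,0}(\gR'/\sigma)$ with $s\geq2$. Its differentials land in the groups $E_r^{s+r,n,r-1}$ with $r\geq2$, which we have just shown to vanish. So $y=\varepsilon(\tilde y)$ for some $\tilde y\in H_{n,n-s}(\gR'/\sigma)$. As $H_{n,n-s}(\gK')=0$, naturality of $\varepsilon$ shows that $y$ is in the kernel of
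$$E_2^{s,n,0}(\gR'/\sigma)=H^{s,n}(\sD;\sN)\lra H^{s,n}(\sD;\sK)=E_2^{s,n,0}(\gK').$$
This map is injective by Lemma \ref{lem:Split}, so $y=0$. \qed

\section{Two examples}\label{sec:Examples}

\noindent\textbf{The line $3d=2\,\rk(M)$.} Wang \cite[Theorem 1.2]{Wang} shows that
$$H_{8i+2}(\GL_{12i+4}(\bF_2),\GL_{12i+3}(\bF_2);\bF_2)\neq0\quad\text{ for all }i\geq0.$$
The ring $\cO=\bF_2[[t]]$ is a PID with one ideal of index $2$, and has $\bF_2$ as a retract, so the same non-vanishing holds over $\cO$. The integral relative group in degree $8i+1$ vanishes by Theorem \ref{thm:Integral}, so the one in degree $8i+2$ does not. Thus the last range of that theorem fails at infinitely many points of its boundary line.

\vspace{1ex}

\noindent\textbf{The line $d=\rk(M)$.} Let $\cO_0$ be the coordinate ring of a complex elliptic curve with its origin removed, and let $L_0$ have infinite order in $\Pic(\cO_0)$. For $d\geq1$ put
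$$\cO:=\cO_0\otimes_{\mathbb C}\mathbb C(t_1,\ldots,t_d),\qquad L':=L_0\otimes_{\cO_0}\cO,\qquad M:=L'\oplus\cO^{d-1}.$$
The top equivariant Chern class of $M\oplus\cO$ (constructed as in \cite{Gillet}), taken in motivic cohomology, gives a map
$$c_{d+1}:H_d(\GL(M\oplus\cO);\bQ)\lra H^{d+2}(\mathrm{Spec}\,\cO;\bQ(d+1)).$$
It vanishes on the image of $H_d(\GL(M);\bQ)$, because over that subgroup the equivariant bundle has a trivial summand.

Let $\bZ^d$ act on $L'\oplus\cO^d$, with the $i$th generator multiplying the $i$th copy of $\cO$ by $t_i$. By the Whitney formula $c_{d+1}$ sends the fundamental class of $\bZ^d$ to $\pm c_1(L')\cup[t_1]\cup\cdots\cup[t_d]$. Taking residues along $t_1=0,\ldots,t_d=0$ in turn carries this class to $\pm c_1(L_0)$, which is non-zero in $\Pic(\cO_0)\otimes\bQ$. Hence
$$H_d(\GL(M\oplus\cO),\GL(M);\bQ)\neq0\quad\text{with }d=\rk(M),$$
and the range of Theorem \ref{thm:SlopeOne} cannot be improved in any degree.

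\begin{thebibliography}{GKRW18b}

\bibitem[Ada66]{Adams} J.~F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. \textbf{62} (1966).

\bibitem[AM24]{AM} D.~Armeanu and J.~Miller, \emph{On split Steinberg modules and Steinberg modules}, arXiv:2407.18208.

\bibitem[BMS24]{BMS} C.~Bernard, J.~Miller, and R.~J. Sroka, \emph{Partial bases and homological stability of $\GL_n(R)$ revisited}, arXiv:2405.09998.

\bibitem[Cha80]{Charney} R.~Charney, \emph{Homology stability for $\GL_n$ of a Dedekind domain}, Invent. Math. \textbf{56} (1980).

\bibitem[CFP19]{CFP} T.~Church, B.~Farb, and A.~Putman, \emph{Integrality in the Steinberg module and the top-dimensional cohomology of $\mathrm{SL}_n\cO_K$}, Amer. J. Math. \textbf{141} (2019).

\bibitem[CJ24]{CJ} D.~Clausen and M.~{\O}. Jansen, \emph{The reductive Borel--Serre compactification as a model for unstable algebraic K-theory}, Selecta Math. (N.S.) \textbf{30} (2024).

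\bibitem[Fri17]{Friedrich} N.~Friedrich, \emph{Homological stability of automorphism groups of quadratic modules and manifolds}, Doc. Math. \textbf{22} (2017).

\bibitem[GKRW18a]{GKRW1} S.~Galatius, A.~Kupers, and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[GKRW18b]{GKRW3} S.~Galatius, A.~Kupers, and O.~Randal-Williams, \emph{$E_\infty$-cells and general linear groups of finite fields}, arXiv:1810.11931.

\bibitem[Gil81]{Gillet} H.~Gillet, \emph{Riemann--Roch theorems for higher algebraic K-theory}, Adv. Math. \textbf{40} (1981).

\bibitem[Jan24]{Jansen} M.~{\O}. Jansen, \emph{Unstable algebraic K-theory: homological stability and other observations}, arXiv:2405.02065.

\bibitem[JM24]{JM} M.~{\O}. Jansen and J.~Miller, \emph{A criterion for slope 1 homological stability}, arXiv:2407.01124.

\bibitem[KMP22]{KMP} A.~Kupers, J.~Miller, and P.~Patzt, \emph{Improved homological stability for certain general linear groups}, arXiv:2106.12363.

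\bibitem[MM65]{MM} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965).

\bibitem[NS90]{NS} Yu.~P. Nesterenko and A.~A. Suslin, \emph{Homology of the full linear group over a local ring, and Milnor's K-theory}, Math. USSR-Izv. \textbf{34} (1990).

\bibitem[RW24]{RW24} O.~Randal-Williams, \emph{Homological stability for general linear groups over Dedekind domains}, arXiv:2405.07566.

\bibitem[RW25]{RW25} O.~Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

\bibitem[RWW17]{RWW} O.~Randal-Williams and N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017).

\bibitem[Sch17]{Schlichting} M.~Schlichting, \emph{Euler class groups and the homology of elementary and general linear groups}, Adv. Math. \textbf{320} (2017).

\bibitem[vdK80]{vdK} W.~van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. \textbf{60} (1980).

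\bibitem[vdKS77]{vdKS} W.~van der Kallen and M.~R. Stein, \emph{On the Schur multipliers of Steinberg and Chevalley groups over commutative rings}, Math. Z. \textbf{155} (1977).

\bibitem[Wan26]{Wang} K.~Wang, \emph{Periodic families in the homology of $\GL_n(\bF_2)$}, arXiv:2601.12431.

\end{thebibliography}

\end{document}
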